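\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\numberwithin{equation}{section}

\def\G{\Gamma}
\def\e{\varepsilon}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\B{\mathcal B}
\def\A{\mathcal A}
\def\E{\mathcal E}
\def\dist{\operatorname{dist}}
\def\Fill{\operatorname{Fill}}

\begin{document}

\title[The optimal constant for mapping tori]
{The optimal isoperimetric constant for mapping tori of free group automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
For every $\e>0$, the mapping torus of any automorphism of a finitely generated free group acts geometrically on a contractible Riemannian manifold with boundary in which every loop of length $L$ bounds a disc of area at most $(1+\e)L^2/4\pi$. The constant $1/4\pi$ cannot be lowered, and in general $\e$ cannot be taken to be $0$.
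\end{abstract}

\maketitle

\section{Introduction}

Bridson and Groves \cite{BG2,BG} showed that the Dehn function of the mapping torus of a free group automorphism is at most quadratic. We shall prove that, in a suitable geometric model, their inequality holds with a constant as close as one likes to that of the Euclidean plane.

\begin{thmA}\label{Main}
Let $\phi$ be an automorphism of a finitely generated free group $F$, and let $\e>0$. Then $F\rtimes_\phi\Z$ is the fundamental group of a compact aspherical Riemannian manifold with boundary in whose universal cover every Lipschitz loop, of any length $L$, bounds a Lipschitz disc of area at most
\[ \frac{1+\e}{4\pi}\,L^2 .\]
\end{thmA}

This bound is optimal. Small circles show that $1/4\pi$ cannot be lowered. Nor can one take $\e=0$: by a theorem of Lytchak and Wenger \cite{LW} the universal cover would then be CAT(0), and Gersten \cite{Ge} showed that the mapping torus of $a\mapsto a$, $b\mapsto ba$, $c\mapsto ca^2$ is not a CAT(0) group.

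Both obstructions persist at large scales. Write $\Fill(\gamma)$ for the infimal area of Lipschitz discs bounding a loop $\gamma$ in a space $X$, and $\delta_X(L)$ for the supremum of $\Fill(\gamma)$ over Lipschitz loops of length at most $L$. Let $\iota(\G)$ be the infimum of $\limsup_{L\to\infty}\delta_X(L)/L^2$ over all proper geodesic spaces $X$ on which the group $\G$ acts geometrically.

\begin{corA}\label{Iota}
If $\G=F\rtimes_\phi\Z$ is hyperbolic then $\iota(\G)=0$, and otherwise $\iota(\G)=1/4\pi$. For Gersten's group the infimum is not attained.
\end{corA}

Wenger \cite{W1} proved that an asymptotic constant below $1/4\pi$ forces hyperbolicity. We see that no constant above $1/4\pi$ forces a group to be CAT(0). Nevertheless, all of our groups come arbitrarily close to being so.

\begin{corA}\label{Triangles}
For every $\nu>0$, the group $F\rtimes_\phi\Z$ acts geometrically on a proper geodesic space in which every geodesic triangle satisfies the {\rm CAT(0)} inequality up to an error of $\nu$ times its perimeter.
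\end{corA}

The quadratic inequality was first proved for polynomially growing automorphisms by Macura \cite{Ma}. The general case can now be reduced to hers by means of relative hyperbolicity \cite{GL,Gh,DL}. Sun \cite{Su} has treated mapping tori of one-ended torsion-free hyperbolic groups, and Linton \cite{Li} has studied finitely generated mapping tori of free groups of infinite rank. These results concern the order of growth of the Dehn function and say nothing about the constant. As far as we know, Theorem \ref{Main} was previously available, with a metric space in place of a manifold, only for those mapping tori known to be CAT(0). They include the hyperbolic ones \cite{HW}; see \cite{De} for the situation in rank $3$.

Our model is a bundle of convex cocompact hyperbolic manifolds over a very long circle. For a stack of corridors to have nearly Euclidean area, its width must be a nearly convex function of time. Brinkmann \cite{Br} bounded $|\phi^i(g)|$ by a multiple of $|g|+|\phi^n(g)|$ for $0\le i\le n$, and Bridson and Groves bounded the lengths of corridors in general diagrams, but we cannot afford a multiplicative constant. Sections \ref{s:Convex}, \ref{s:Stacks} and \ref{s:Average} show that the constant disappears once word length has been averaged over many iterates of $\phi$. Section \ref{s:Sectors} converts convexity into the Euclidean inequality. Section \ref{s:Circuits} deals with arbitrary loops in the polynomially growing case, by an induction over cyclic splittings of the kind used by Macura. Section \ref{s:Manifold} realises the averaged lengths in hyperbolic space, and Section \ref{s:Filling} assembles the proof.

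The Bracketing Theorem of \cite{BG2} is used in Lemma \ref{Crude}, so this is not a new proof of the quadratic bound. The dimension of our manifold depends on $\phi$ and $\e$, and we do not know whether a $2$-complex would suffice.

The reader may find it best to begin with Section \ref{s:Sectors} and the statements of Propositions \ref{CircuitProp}, \ref{StackArea} and \ref{Fibres}, and then to read Section \ref{s:Filling}.

\setcounter{tocdepth}{1}
\tableofcontents

\section{Lengths, Levels and Peripheral Subgroups}\label{s:Prelim}

We assume that $F\ne1$, fix a basis $\B$ with word length $|\cdot|$, and write
\[\G=\langle F,t\mid t^{-1}gt=\phi(g)\rangle,\qquad \G_p=F\rtimes\langle t^p\rangle.\]
Given a function $f$ and $a<b$, we write $f^{a,b}$ for the affine function that agrees with $f$ at $a$ and $b$.

\begin{convention}
The letter $C$ denotes a constant that may change from line to line. It depends on the data fixed in the statement being proved, but never on the lines, circuits, stacks or loops under consideration. The same applies to $O(1)$, $O(n)$ and so on. The constants in $O(\e)$ and $O(\e_1)$ are absolute, and $\e$ is always assumed to be small.
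\end{convention}

\subsection{Lengths and levels}

\begin{definition}
A {\em length} on a finitely generated free group $P$ is a function $\|\cdot\|$ such that $d(x,y)=\|x^{-1}y\|$ is a metric, bi-Lipschitz to a word metric, with $d(x,y)+d(y,z)\le d(x,z)+C$ whenever $y\in[x,z]$ in the Cayley tree.
\end{definition}

By the stability of quasigeodesics, this notion is independent of the basis. It is preserved by automorphisms, by positive linear combinations, and by restriction to finitely generated subgroups. If $z\ne1$, the sequence $\|z^j\|$, $j\geq 0$, is additive up to bounded error, so $\|z^j\|=c|j|+O(1)$ with $c>0$. Projecting $y\in P$ to the axis of $z$, we find that
\begin{equation}\label{Axis}
\|z^jy\|=c\,|j-j_y|+c_y+O(1)
\end{equation}
for suitable $j_y$ and $c_y$, with an error independent of $y$.

In a group $\Lambda=P\rtimes\Z$, the {\em height} of an element is its image in $\Z$, and the elements of height $k$ form {\em level} $k$. (In $\G_p$, the element $t^p$ has height one.) Each level is a coset of $P$, so it is the vertex set of a tree and carries the metric $d(x,y)=\|x^{-1}y\|$. Left multiplication preserves these metrics. Right multiplication by a fixed element is uniformly bi-Lipschitz.

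\begin{definition}[Triangular groups]
We say that $\Lambda=P\rtimes\Z$ is {\em triangular} if either $P=1$, or else $\Lambda$ acts without inversions on a tree so that $P$ acts freely and transitively on the edges, and each vertex stabiliser is a triangular group $P_v\rtimes\Z$, where $P_v\le P$ has smaller rank than $P$.
\end{definition}

\subsection{Choosing an iterate}

\begin{theorem}\label{RelHyp}
For some $p\ge1$, the group $\G_p$ is hyperbolic relative to a finite family of triangular subgroups $\Lambda_i=P_i\rtimes\langle\tau_i\rangle$, with $P_i\le F$ finitely generated and $\tau_i\in t^pF$. (The family may be empty, or consist of $\G_p$.)
\end{theorem}

\begin{proof}
The group $\G$ is hyperbolic relative to the mapping tori of the maximal polynomially growing subgroups of $F$, which are finitely generated \cite[Theorem 4]{DL}; see also \cite{GL,Gh}. So $\G_p$ is hyperbolic relative to its intersections with finitely many conjugates of these. A polynomially growing outer automorphism has a unipotent power \cite[Corollary 5.7.6]{BFH}. Hence, for suitable $p$, each intersection has the form $P_i\rtimes\langle\tau_i\rangle$ with $\tau_i\in t^pF$ acting unipotently.

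By \cite[Theorem 1.1]{BFH2}, this action is represented by a map of a graph with edges $E_1,\dots,E_r$ that fixes the vertices and sends $E_j$ to $v_jE_ju_j$, where $u_j,v_j$ are loops in the earlier edges. If $E_r$ cuts off a tree, delete both and start again. Otherwise the tree dual to $E_r$ is as required, by induction on rank.
\end{proof}

We fix this $p$. Left cosets of the $\Lambda_i$ are called {\em peripheral}. A {\em relative geodesic} is a geodesic for the generating set $\B\cup\{t^p\}\cup\bigcup\Lambda_i$.

\begin{theorem}[Osin]\label{Osin}
The group $\G_p$ has a finite relative presentation with linear relative Dehn function. Moreover, in the ordinary word metric of $\G_p$:
\begin{enumerate}
\item if a relative geodesic joins the ends of an edge-path of length $n\ge2$, then its vertices lie within $C\log n$ of that path;
\item if $Q\ne Q'$ are peripheral cosets, then any two relative geodesics from $Q$ to $Q'$ have a pair of vertices at distance at most $C$.
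\end{enumerate}
\end{theorem}

\begin{proof}
The first assertion is the definition used in \cite{O1}. By \cite[Theorem 3.26]{O1}, each vertex on one side of a relative geodesic triangle is at bounded word distance from a vertex on another side; (1) follows by bisection. For (2), shorten the geodesics so that they meet $Q$ only in their initial vertices, and complete them to a quadrilateral with an edge in $Q$ and an edge in $Q'$. The former edge is an isolated component, so it has bounded word length by \cite[Proposition 3.2]{O2}.
\end{proof}

\subsection{Projections}

Let $Q$ be a left coset of a subgroup $\Lambda=P\rtimes\langle\tau\rangle$, where $P\le F$ is finitely generated and $\tau\in t^pF$. For $x\in\G_p$, choose a nearest point $\pi(x)$ of $Q$ in the level of $x$. The {\em hull} of $Q$ in a level is the subtree spanned by the points of $Q$ in that level.

\begin{lemma}\label{Proj}\
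\begin{enumerate}
\item If $x^{-1}y$ ranges over a finite set, then so does $\pi(x)^{-1}\pi(y)$.
\item If $x$ and $y$ lie in the same level, then $[x,y]$ meets the hull of $Q$ in a segment of length $|\pi(x)^{-1}\pi(y)|+O(1)$. For any length on $F$ we have $\|\pi(x)^{-1}\pi(y)\|\le\|x^{-1}y\|+C$.
\item In each level, the hulls of distinct peripheral cosets meet in a set of bounded diameter.
\end{enumerate}
\end{lemma}

\begin{proof}
As $P$ is finitely generated, $\pi$ is at bounded distance from the projection to the hull. This gives (2). Right multiplication by $\tau$ is a bi-Lipschitz map between consecutive levels that preserves $Q$, so it commutes with $\pi$ up to bounded error. This gives (1). A sufficiently long overlap of hulls would give an infinite subgroup of $F$ stabilising both cosets, contrary to the almost malnormality of peripheral subgroups.
\end{proof}

Parts (1) and (2) do not depend on the choice of $p$.

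\section{Convexity in Triangular Groups}\label{s:Convex}

In this section $\Lambda=P\rtimes\Z$ is triangular and $P$ carries a length.

\begin{definition}[Lines]
A {\em line} of {\em type} $\tau$ is a coset $\alpha=x\langle\tau\rangle$, where $\tau$ has height one. Its point of height $k$ is denoted $\alpha(k)$. The {\em width} of a pair of lines is the function $f(k)=d(\alpha(k),\alpha'(k))$. Two lines are {\em parallel} if they have the same stabiliser, in which case their width is constant.
\end{definition}

\subsection{Using the splitting}\label{ss:Tree}

Suppose that $P\ne1$, and let $e_*$ be an edge of the tree on which $\Lambda$ acts, with ends $v_0,v_1$. Its stabiliser is generated by an element $t_0$ of height one. To the edge $e=xe_*$ we associate the line $\alpha_e=x\langle t_0\rangle$. Given a finite set $\Omega$ of vertices containing $v_0$ and $v_1$, we say that $x\in\Lambda$ is {\em near} the vertex $v$ if $x^{-1}v\in\Omega$. Thus the points of $\alpha_e$ are near both ends of $e$.

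\begin{lemma}\label{Near}\
\begin{enumerate}
\item Let $x,y$ be points of level $k$ that are near $v,v'$ respectively, and let $e_1,\dots,e_r$ be some of the edges of $[v,v']$, taken in order. Then
\[d(x,\alpha_{e_1}(k))+d(\alpha_{e_1}(k),\alpha_{e_2}(k))+\dots+d(\alpha_{e_r}(k),y)\le d(x,y)+Cr.\]
\item There are elements $c_\omega\in P$, for $\omega\in\Omega$, such that for each $v$ the map $x\mapsto xc_{x^{-1}v}$ takes the points near $v$ into a single left coset of the stabiliser of $v_0$ or of $v_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By induction we may take $r=1$. The path from $v$ to $v'$ through the vertices $zv_0$, with $z\in[x,y]$, must cross $e_1$. So for some $z\in[x,y]$ the edge $z^{-1}e_1$ lies in a fixed finite set, and hence so does $z^{-1}\alpha_{e_1}(k)=\alpha_{z^{-1}e_1}(0)$.

(2) Choose one representative in $\{v_0,v_1\}$ for each orbit of vertices. As $P$ is transitive on each orbit, we can take $c_\omega$ to carry the appropriate representative to $\omega$.
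\end{proof}

\subsection{Widths are almost convex}

\begin{proposition}\label{Convex}
Consider the widths $f$ of all pairs of lines with types in a fixed finite set.
\begin{enumerate}
\item For each $\e>0$ there exist $s,C$ such that, if $a\le k\le b$ and $b-a\ge s$,
\[f(k)\le f^{a,b}(k)+\e\big(f(a)+f(b)\big)+C.\]
\item For each non-parallel pair there are $c_\pm>0$ and integers $d_\pm\ge1$ with $f(k)\sim c_\pm|k|^{d_\pm}$ as $k\to\pm\infty$.
\item For each $R$ there exists $s$ such that $f(a)+f(b)\ge R$ whenever the lines are not parallel and $b-a\ge s$.
\end{enumerate}
\end{proposition}

\begin{proof}
First note that (1) and (2) imply (3). If $f(a)+f(b)<R$, then (1) bounds $f$ on $[a,b]$. So if $b-a$ is large, the sequence $\alpha(k)^{-1}\alpha'(k)$ takes some value twice. It obeys an invertible recursion $g\mapsto\tau^{-1}g\tau'$, so it is periodic, and the lines are parallel by (2).

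We prove (1) and (2) by induction on the rank of $P$. If $P=1$ there is only one line. Otherwise, add $t_0$ to the set of types. Let $\Omega$ contain a fixed vertex of each elliptic type, and the ends of an edge $e_\tau$ on the axis of each hyperbolic type $\tau$.

\smallskip
\noindent{\bf Case 1: both types are elliptic.} All the points of $\alpha$ are near a single vertex $v$ fixed by its stabiliser, and likewise for $\alpha'$ and $v'$. Let $\alpha=\alpha_0,\alpha_1,\dots,\alpha_r,\alpha_{r+1}=\alpha'$, where $\alpha_1,\dots,\alpha_r$ are the lines of the successive edges of $[v,v']$. Lemma \ref{Near}(2) moves $\alpha_i$ and $\alpha_{i+1}$ a bounded distance, without changing their stabilisers, to lines in a coset of a vertex group, with types in a fixed finite set. So the widths $f_i$ of the pairs $\alpha_i,\alpha_{i+1}$ satisfy (1)--(3).

Let $I$ be the set of $i$ for which $\alpha_i$ and $\alpha_{i+1}$ are not parallel. Apply Lemma \ref{Near}(1) only to the lines that occur in these pairs. This gives a number $c\ge0$, independent of $k$, with
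\[f(k)=c+\sum_{i\in I}f_i(k)+O(|I|).\]
Now (2) follows, as does (1) with an additional error $C|I|$. If $b-a$ is large, then (3) gives $R|I|\le f(a)+f(b)+C|I|$ with $R$ as large as we please. The additional error is then at most $\e(f(a)+f(b))$.

\smallskip
\noindent{\bf Case 2: both types are hyperbolic, and the axes of the stabilisers overlap in a segment longer than the sum of their translation lengths.} Let $g,g'$ be the generators of height one of the stabilisers. A commutator of $g^{\pm1}$ and $g'^{\pm1}$ fixes an edge and lies in $P$, so $g$ and $g'$ commute. Therefore $f(k)=\|z^k\alpha(0)^{-1}\alpha'(0)\|$, where $z=\alpha(0)^{-1}g^{-1}g'\alpha(0)$ commutes with the type $\tau$ of $\alpha$. The centraliser of $\tau$ in $P$ acts faithfully by translations on the axis of $\tau$, so it is cyclic. Applying \eqref{Axis} to its generator gives (1) and (2), since $z=1$ only if the lines are parallel.

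\smallskip
\noindent{\bf Case 3: the remaining pairs.} We may suppose that the type $\tau$ of $\alpha$ is hyperbolic. The edges $e_i=\alpha(i)e_\tau$ are evenly spaced along an axis. Put $\beta_i=\alpha_{e_i}$. Then $\beta_i(i)$ is at bounded distance from $\alpha(i)$, and the functions
\[\psi(j)=d\big(\beta_i(i+j),\beta_{i+1}(i+j)\big),\qquad \Psi(j)=d\big(\beta_i(i+j),\alpha(i+j)\big)\]
depend only on $\tau$.

If $\beta_0$ and $\beta_1$ are not parallel, then $\psi$ is asymptotic to a power at each end, by Case 1. By Lemma \ref{Near}(1), $\Psi(j)$ is the sum of the values of $\psi$ between $0$ and $j$, up to $O(|j|+1)$. If they are parallel, then $\psi$ is constant and $\tau$ commutes with the height one generator $g$ of the stabiliser of $e_\tau$. So $\Psi(j)=\|(g^{-1}\tau)^j\|+O(1)$, where $g\ne\tau$. In either event,
\begin{equation}\label{PsiAsymp}
\Psi(j)\sim\Psi^*(j)\quad\text{and}\quad \psi(j+l)=o(\Psi^*(j))\quad\text{as }|j|\to\infty
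\end{equation}
for each fixed $l$, where $\Psi^*$ is a convex function of the form $c_\pm|j|^{d_\pm}$ with $c_\pm>0$ and $d_\pm\ge1$.

The points of $\alpha'$ are near either a single vertex or the vertices of an axis. As we are not in Case 2, these vertices project to the axis of $\alpha$ between $e_{i-l}$ and $e_{i+l}$, for some $i$ and a bounded $l$. Let $f_1$ be the width of the pair $\beta_i,\alpha'$. By the triangle inequality, $f(k)\le\Psi(k-i)+f_1(k)$. For $k>i+l$, Lemma \ref{Near}(1) applied to $e_{i+l}$ gives
\[f(k)\ge\Psi(k-i)+f_1(k)-2d\big(\beta_i(k),\beta_{i+l}(k)\big)-C.\]
The case $k<i-l$ is similar, and for the other values of $k$ the difference $f-f_1$ is bounded. So by \eqref{PsiAsymp}, for each $\e$ there is $C$ with
\[\big|f(k)-\Psi^*(k-i)-f_1(k)\big|\le\e\Psi^*(k-i)+C.\]
Thus (1) and (2) for $f$ follow from the same statements for $f_1$. As $\beta_i$ has elliptic type, at most two such reductions bring us to Case 1.
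\end{proof}

Applying (2) to the lines $\langle\tau_i\rangle$ and $a\langle\tau_i\rangle$, with $a$ in a basis of $P_i$, we obtain an integer $d\ge1$, fixed from now on, such that
\begin{equation}\label{Poly}
|\tau_i^{-k}g\tau_i^k|\le C(1+|k|)^d|g|\qquad(g\in P_i,\ k\in\Z).
\end{equation}

\section{The Sector Lemma}\label{s:Sectors}

Place the elements of $\Z/n$ in order round a circle. A map $q:\Z/n\to\Z/n$ is {\em planar} if no two of the chords joining $i$ to $q(i)$ cross. Chords may share endpoints, coincide, or be degenerate. The following lemma is the source of the constant $1/4\pi$ for all but the shortest loops.

\begin{lemma}[Sector Lemma]\label{Sector}
Let $z_i$, for $i\in\Z/n$, be points of a metric space, and let $m_i\ge0$ satisfy $m_i^2+d(z_i,z_{i+1})^2\le\ell^2$. If $q$ is planar, then
\[\frac12\sum_i m_i\,d(z_i,z_{q(i)})\le\frac{(n\ell)^2}{4\pi}+n\ell^2.\]
\end{lemma}

\begin{proof}
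Enlarge each point $i$ to a short arc, and perturb the chords so that they are disjoint and non-degenerate. Thicken the $i$-th chord to a triangle $\Delta_i$, with base in arc $i$ and apex in arc $q(i)$, keeping the triangles disjoint. Extend them to a triangulation, without interior vertices, of the polygon spanned by their $3n$ vertices.

In arc $i$, label the vertices up to and including the first end of the base by $z_i$, and the others by $z_{i+1}$. To each edge that is not a base, assign as length the distance between its labels. Thus the sides of the polygon other than the bases have length $0$. If the other two edges of $\Delta_i$ have lengths $r,r'$, give its base the length $\min\{\ell,r+r'\}$. All triangle inequalities hold, so we can lay the triangles out in the Euclidean plane, one after another and all positively oriented. The boundary becomes a closed polygonal curve of length at most $n\ell$ whose signed area is the sum of the areas of the triangles. By the classical isoperimetric inequality for signed area, this sum is at most $(n\ell)^2/4\pi$.

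If $r+r'\ge\ell$, then Heron's formula gives
\[16\,\mathrm{Area}(\Delta_i)^2=\big((r+r')^2-\ell^2\big)\big(\ell^2-(r-r')^2\big)\ge(r+r'-\ell)^2m_i^2.\]
So in all cases $\mathrm{Area}(\Delta_i)\ge\frac14m_i(r+r'-\ell)$. Since $r+r'\ge2d(z_i,z_{q(i)})-3\ell$, this is at least $\frac12m_id(z_i,z_{q(i)})-\ell^2$.
\end{proof}

\begin{definition}[Sector sums]
Consider a cyclic sequence of {\em stations}, with {\em heights} $h_i\in\R$ and {\em masses} $m_i\ge0$. Its {\em sector sum} is
\[N=\max_{q\ \mathrm{planar}}\ \frac12\sum_im_i\,|h_i-h_{q(i)}|.\]
\end{definition}

\begin{lemma}\label{Merge}
The sector sum does not decrease if one merges two consecutive stations of equal height, adding their masses, or if one deletes a massless station whose height lies between those of its neighbours.
\end{lemma}

\begin{proof}
Identifying consecutive points of the circle creates no crossings. In the first case, keep the outgoing chord with the greater height difference. In the second, redirect all the chords arriving at the deleted station to one neighbour, or else all to the other. One of these choices does not decrease the sum, because $x\mapsto\sum m_i|h_i-x|$ is convex.
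\end{proof}

\section{Circuits in Triangular Groups}\label{s:Circuits}

Again $\Lambda=P\rtimes\Z$ is triangular and $P$ carries a length. Let $\Theta$ be a finite set of elements whose heights are $0$ or $\pm1$.

\begin{definition}[Circuits and their area]
A {\em circuit} $c$ of {\em size} $n=n(c)$ is a cyclic sequence of $n$ stations $(x_i,y_i)$, each a pair of points in one level, with $y_i^{-1}x_{i+1}\in\Theta$. The mass of the station is $d(x_i,y_i)$. We write $m(c)$ for the total mass and $N(c)$ for the sector sum.

If $y_i$ and $x_{i+1}$ lie in different levels, they form a {\em step}. A {\em bracketing} is a non-crossing matching of each upward step with a downward step between the same levels. The {\em width} of a bracket is the distance between the lower ends of its two steps. The {\em area} $A(c)$ is the least total width of a bracketing.
\end{definition}

\begin{proposition}\label{CircuitProp}
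For each $\e>0$ there is $C$ such that every circuit $c$ of size $n$ and mass $m$ satisfies
\[A(c)\le N(c)+\e mn+C(m+n^2).\]
\end{proposition}

The proof is by induction on the rank of $P$, and occupies the rest of this section. If $P=1$ then $A(c)=0$. Otherwise we use the notation of Subsection \ref{ss:Tree}.

Moving the points of a circuit a bounded distance within their levels changes $A$ and $m$ by $O(n)$, and $N$ by $O(n^2)$. This has two consequences. First, by induction and Lemma \ref{Near}(2), {\em the proposition holds for circuits whose points are all near one vertex}. Secondly, we may assume that $\Theta=\{1,t_0^{\pm1}\}$.

\subsection{Cutting into pieces}

As $t_0$ fixes $v_0$, the geodesics $[x_iv_0,y_iv_0]$ form a closed path in the tree. Choose a non-crossing matching of each edge of this path with an opposite traversal of the same edge. Matched edges belong to different stations. Group the matched pairs into classes according to the two stations involved. By planarity there are at most $2n$ classes, and the edges in a class are consecutive in both stations.

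Select the first and last pair in each class. If a selected pair traverses $e$, subdivide both of its stations at the points of $\alpha_e$ in their levels, and join these two points by a {\em cut} running along $\alpha_e$, with a massless station in each intermediate level. The subdivided circuit $c'$ has size at most $9n$. By Lemma \ref{Near}(1), subdivision adds $O(n)$ to the mass.

The cuts divide $c'$ into circuits, which we call {\em pieces}. Each station of $c'$ belongs to exactly one piece. A piece that lies between the two cuts of one class is a {\em strip}; it consists of those cuts and two stations of $c'$. In any other piece, all points are near one vertex. Summing over the pieces $R$, we have
\begin{equation}\label{Additive}
\begin{gathered}
A(c)\le\sum A(R),\qquad \sum m(R)\le m+Cn,\\ \sum N(R)\le N(c)+Cn^2.
\end{gathered}
\end{equation}
For the first inequality, take a bracketing of each piece, concatenate brackets across the cuts, discard closed chains, and use the triangle inequality. For the last, delete the stations in the interiors of the cuts using Lemma \ref{Merge}. Planar maps for the pieces then combine to a planar map for $c'$, so $\sum N(R)\le N(c')$. Merging stations gives $N(c')\le N(c)+Cn^2$.

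The pieces are the vertices of a tree whose edges are the cuts; choose a root. Let $\omega(R)$ be the number of stations of $c'$ in $R$ and its descendants. Let $R'$ be a child of $R$ with $\omega(R')$ maximal, and put $\Phi(R)=\omega(R)-\omega(R')\ge1$. If $R$ has no child, put $\Phi(R)=\omega(R)$. The cuts that separate $R$ from its parent and from $R'$ are called {\em distinguished}.

The cut between $R$ and its parent has fewer than $\omega(R)$ steps. Hence $n(R)\le2\omega(R)$, and at most $\Phi(R)$ stations of $R$ lie outside the interiors of its distinguished cuts. Also $\omega(R)\Phi(R)\le\omega(R)^2-\sum\omega(R'')^2$, where $R''$ runs over the children of $R$. These bounds telescope to give
\begin{equation}\label{Telescope}
\sum n(R)\Phi(R)\le2(9n)^2.
\end{equation}
In view of \eqref{Additive} and \eqref{Telescope}, Proposition \ref{CircuitProp} follows from the next lemma.

\subsection{The area of a piece}

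\begin{lemma}
For each $\e>0$ there is $C$ such that every piece satisfies
\[A(R)\le N(R)+O(\e)\,m(R)n(R)+C\big(m(R)+n(R)\Phi(R)\big).\]
\end{lemma}

\begin{proof}
Let $s$ be as in Proposition \ref{Convex}(1). Suppose first that $R$ is a strip between heights $0$ and $H$, bounded by lines of width $f$. Then $N(R)\ge Hm(R)/2$ and $A(R)=\sum_{0\le k<H}f(k)$. If $H\ge s$, this sum is at most $(H+1)((\frac12+\e)m(R)+C)$. If $H<s$, it is at most $C(m(R)+1)$.

Now suppose that $R$ is near a vertex. Let $C_0$ be the constant of Proposition \ref{CircuitProp} for such circuits. Fix an integer $r\ge\max\{s,1/\e,C_0/\e\}$, and put $\Phi=\Phi(R)$ and $T=r\Phi$. If $n(R)\le10T$, then $C_0n(R)^2\le Cn(R)\Phi$ and we are done.

Otherwise, the distinguished cuts contain at least $9T$ steps, and the rest of $R$ contains at most $\Phi$. So there are two such cuts, they run in opposite directions, and their ranges of heights intersect in an interval, say $[0,H]$, with $4T\le H\le n(R)$. The rest of $R$ consists of two arcs: one of mass $a$ with heights within $\Phi$ of $0$, and one of mass $b$ with heights within $\Phi$ of $H$. Sending all the stations of each arc to the first station of the other is planar. Hence
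\begin{equation}\label{Nlower}
N(R)\ge\tfrac12(H-2\Phi)(a+b)\ge(\tfrac12-\e)H(a+b).
\end{equation}

Let $f$ be the width of the two lines, and put $g(k)=f(k)+f(H-k)$. Divide $R$ by new stations at heights $T$ and $H-T$ into a lower circuit $R_0$, a middle part, and an upper circuit $R_1$. The circuits $R_0,R_1$ are near a vertex, have size at most $5T$, and have heights in a range of length $T+\Phi$. So the inductive hypothesis gives
\begin{equation}\label{Ends}
A(R_0)+A(R_1)\le(\tfrac12+7\e)\,T\big(a+b+g(T)\big)+CT^2.
\end{equation}
More than $\Phi$ away from $0$ and $H$ there are only two steps at each height, and they must be bracketed together. Thus
\[A(R_0)+A(R_1)\ge\sum_{\Phi<k<T}g(k).\]
For these $k$, apply Proposition \ref{Convex}(1) on $[k,H-k]$ at the points $T$ and $H-T$, and add. This gives $g(T)\le(1+2\e)g(k)+C$. There are at least $(1-2\e)T$ such $k$, so comparison with \eqref{Ends} yields
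\[g(T)\le(1+O(\e))(a+b)+CT.\]
By Proposition \ref{Convex}(1) again, the middle part has area at most
\[(H-2T+1)\big((\tfrac12+\e)g(T)+C\big).\]
Adding \eqref{Ends}, we obtain $A(R)\le(\frac12+O(\e))H(a+b)+CHT$. Together with \eqref{Nlower}, this proves the lemma.
\end{proof}

\section{Stacks for an Arbitrary Automorphism}\label{s:Stacks}

We return to $\G$. Here it will be enough to study stacks of corridors, and polynomial errors will do no harm. Fix $K\ge1$.

\begin{definition}[Stacks]
A {\em stack} is a pair of sequences $(x_k),(y_k)$ in $F$, indexed by $\Z$, such that $|\phi^k(x_k^{-1}x_{k+1})|\le K$ and $|\phi^k(y_k^{-1}y_{k+1})|\le K$. Its {\em width} is $u(k)=|\phi^k(x_k^{-1}y_k)|$.
\end{definition}

Thus the sequences $x_kt^k$ and $y_kt^k$ have increments in a finite subset of $tF$, and $u(k)$ is the distance between them in level $k$.

\begin{lemma}[Bridson--Groves]\label{Crude}
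There is $K_1\ge1$ such that every stack satisfies $u(k)\le K_1(u(a)+u(b)+b-a)$ for $a\le k\le b$.
\end{lemma}

\begin{proof}
By the Bracketing Theorem of \cite{BG2}, the letters $t^{\pm1}$ in a null-homotopic word of length $n$ can be matched in inverse pairs, without crossings, so that each pair encloses an element of $F$ of length at most $Cn$. The word read round the stack between levels $a$ and $b$ has only one non-crossing matching.
\end{proof}

\begin{proposition}\label{StackConvex}
For each $\e>0$ there exist $s,C$ with the following property. If $a<k<b$ are congruent modulo $p$, with $b-a\ge s$ and $\min\{k-a,b-k\}\ge\e(b-a)$, then every stack satisfies
\[u(k)\le u^{a,b}(k)+\e\big(u(a)+u(b)\big)+C(b-a)^{d+3}.\]
\end{proposition}

We translate by a power of $t$, keep every $p$-th level, and change notation. For the rest of this section $x_k,y_k$ are elements of height $k$ in $\G_p$, with increments in a fixed finite set, and $u(k)=|x_k^{-1}y_k|$. Let $\hat u(k)\le u(k)$ be the {\em relative length} of $x_k^{-1}y_k$, that is, its word length in the generators $\B\cup\bigcup P_i$ of $F$.

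\subsection{Relative lengths flare}

\begin{lemma}\label{Flare}
$\sum_{k=a}^b\hat u(k)\le C\big(\hat u(a)+\hat u(b)+b-a\big)$.
\end{lemma}

\begin{proof}
Add to the Cayley graph of $\G_p$ a cone vertex for each peripheral coset, and read letters of $\Lambda_i$ as paths through cone vertices. Write each increment as $t^p$ followed by a word in $\B$, and use shortest relative words in levels $a$ and $b$. By Theorem \ref{Osin}, the resulting $1$-cycle round the stack is a signed sum of at most $C(\hat u(a)+\hat u(b)+b-a)$ translates of finitely many relator cycles.

For $a\le k<b$, define a $1$-cochain $c_k$, supported on the edges that enter the set $U_k$ of group elements of height greater than $k$. On a $t^p$-edge, its value is the relative distance in level $k$ from $x_k$ to the initial vertex. On an edge from the cone vertex of $Q$, its value is the relative distance from $x_k$ to a chosen point of $Q$ in level $k$. Then $c_k$ takes the value $\pm\hat u(k)$ on the cycle round the stack.

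Consider a translate of a relator cycle. If its group vertices all lie in $U_k$, or none do, then $c_k$ vanishes on it. This leaves boundedly many $k$. For these, the points of level $k$ used to evaluate $c_k$ are at bounded relative distance from each other, since each coset visited has a point in level $k$ close to the cycle. The cycle enters $U_k$ as often as it leaves, so the value of $c_k$ is bounded. Now sum over $k$.
\end{proof}

Put $E_j=\sum_{|i-k|\le j}\hat u(i)$. The lemma gives $E_j\le C(E_j-E_{j-1}+2j)$ for $j\ge1$, that is, $E_{j-1}\le\theta E_j+2j$ with $\theta<1$ fixed. Iterating from $j=\min\{k-a,b-k\}$, we see that under the hypotheses of Proposition \ref{StackConvex},
\begin{equation}\label{Decay}
\hat u(k)\le C\theta^{\e(b-a)}\big(u(a)+u(b)\big)+C(b-a)^2.
\end{equation}

\subsection{Proof of Proposition \ref{StackConvex}}

A shortest relative word for $x_k^{-1}y_k$ provides at most $\hat u(k)$ distinct peripheral cosets $Q$ whose hulls cover all but at most $\hat u(k)$ edges of $[x_k,y_k]$. Let $u_Q(j)$ be the length of the intersection of $[x_j,y_j]$ with the hull of $Q$ in level $j$. Using Lemma \ref{Proj}(3) for the second inequality, we have
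\[u(k)\le\sum_Qu_Q(k)+\hat u(k),\qquad\sum_Qu_Q(j)\le u(j)+C\hat u(k).\]
By Lemma \ref{Proj}(1), the projections of $(x_j)$ and $(y_j)$ to a coset $Q$ of $\Lambda_i$ have increments in a fixed finite set. By \eqref{Poly}, for $j\in[a,b]$ they stay within $C(b-a)^{d+1}$ of the lines of type $\tau_i$ through $\pi(x_k)$ and $\pi(y_k)$. So Lemma \ref{Proj}(2) and Proposition \ref{Convex}(1) give
\[u_Q(k)\le u_Q^{a,b}(k)+\e\big(u_Q(a)+u_Q(b)\big)+C(b-a)^{d+1}.\]
Summing over $Q$, we obtain
\[u(k)\le u^{a,b}(k)+\e\big(u(a)+u(b)\big)+C\hat u(k)(b-a)^{d+1}.\]
By \eqref{Decay}, the last term is at most $\e(u(a)+u(b))+C(b-a)^{d+3}$ once $b-a$ is large. \qed

\section{Averaging over Iterates}\label{s:Average}

Proposition \ref{StackConvex} says nothing about short intervals of time. We deal with these by averaging. For an integer $\sigma\ge2$ and $h\in\R$, put
\[w(x)=\max\{\sigma-|x|,0\}^{d+1},\qquad D_h(g)=\sum_{k\in\Z}w(h-k)\,|\phi^k(g)|.\]
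Each $D_h$ is a length on $F$, with uniform constants for $h$ in a bounded interval, and $D_{h+1}=D_h\circ\phi$. From now on $C$ may depend on $\sigma$.

\begin{lemma}\label{Slow}
Given $\e>0$, for all large $\sigma$ we have $D_h(g)\le(1+\e)D_{h'}(g)+C$ for $g\in\bigcup P_i$ and $h,h'\in[0,p]$.
\end{lemma}

\begin{proof}
By \eqref{Poly}, $|\phi^k(g)|\le C'(1+|k|)^d|g|+C_k$, where $C'$ and $C_k$ are independent of $g$ and $\sigma$. There is $r$, independent of $\sigma$, such that $w(h-k)\le(1+\e/2)w(h'-k)$ when $|k|\le\sigma-r$. The other terms of $D_h(g)$ have total at most $C''\sigma^d|g|+C$, with $C''$ independent of $\sigma$. Finally, $D_{h'}(g)\ge(\sigma-p)^{d+1}|g|$.
\end{proof}

The {\em averaged width} of a stack is
\begin{equation}\label{AvWidth}
f(h)=\sum_kw(h-k)u(k)=D_h\big(x_{\lfloor h\rfloor}^{-1}y_{\lfloor h\rfloor}\big)+O(1).
\end{equation}

\begin{proposition}\label{StackArea}
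Given $\e>0$, for all large $\sigma$ there is $C$ such that, for every stack and all real $a<b$,
\[\int_a^bf\le(\tfrac12+\e)(b-a)\big(f(a)+f(b)\big)+C(b-a)^{d+4}.\]
\end{proposition}

\begin{proof}
Let $\e_1$ be small compared with $\e/K_1$, and let $s\ge10p/\e_1$ be given by Proposition \ref{StackConvex} for $\e_1$. The function $w$ is convex on each side of $0$, and for large $\sigma$ it is constant up to a factor $1+\e_1$ on $[-2s,2s]$. Hence
\begin{equation}\label{Local}
f\le(1+\e_1)f^{x,y}\quad\text{on }[x,y]\quad\text{whenever }y-x\le2s.
\end{equation}
This settles the case $b-a\le2s$.

Otherwise, let $\mu$ be the maximum of $f$ on $[a,b]$, and let $a',b'$ be the first and last multiples of $p$ in this interval. Applying \eqref{Local} on $[a,a+s]$ and $[b-s,b]$ gives
\[f(a')\le f(a)+3\e_1\mu,\qquad f(b')\le f(b)+3\e_1\mu.\]
At integers, $f$ is a positive combination of translates of $u$. So for multiples $k$ of $p$ in $[a',b']$, the inequalities of Lemma \ref{Crude} and Proposition \ref{StackConvex} hold for $f$, with their additive terms multiplied by $\sum_jw(j)$. The first of these and \eqref{Local} give $\mu\le2K_1(f(a)+f(b)+6\e_1\mu)+C(b-a)$, whence
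\begin{equation}\label{MuBound}
\mu\le4K_1\big(f(a)+f(b)\big)+C(b-a).
\end{equation}
The second and \eqref{Local} give $f(h)\le f^{a,b}(h)+O(\e_1)\mu+C(b-a)^{d+3}$ whenever $h$ is at least $2\e_1(b-a)$ from both ends. Elsewhere $f\le\mu$. Integrate and apply \eqref{MuBound}.
\end{proof}

\section{Building the Manifold}\label{s:Manifold}

Burger, Iozzi and Monod \cite{BIM} embedded trees equivariantly in infinite-dimensional hyperbolic space. We need an approximate, finite-dimensional analogue for the lengths $D_h$ that is periodic in $h$. We obtain it by exponentiating Haagerup's cocycle \cite{Ha}.

\begin{proposition}\label{Fibres}
Given $\sigma$ and $\e>0$, there are a manifold with boundary $Y$, a point $o\in Y$, a smooth family of Riemannian metrics $(g_h)_{h\in\R}$ on $Y$, and a free, proper, cocompact action of $\G$ on $Y\times\R$ preserving this family, such that:
\begin{enumerate}
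\item $F$ acts on the first factor only, and $t$ acts as the product of a diffeomorphism fixing $o$ with the translation $h\mapsto h+1$;
\item each $(Y,g_h)$ is isometric to a closed convex subset of one fixed rescaled real hyperbolic space;
\item $|\dist_h(xo,yo)-D_h(x^{-1}y)|\le\e D_h(x^{-1}y)+C$ for all $x,y\in F$ and $h\in\R$, where $\dist_h$ is the distance defined by $g_h$.
\end{enumerate}
\end{proposition}

\subsection{A periodic family of cocycles}

Let $b(g)\in\ell^2(F\times\B)$ be the geodesic from $1$ to $g$, regarded as a $1$-chain. This is a cocycle for left translation, and $\|b(g)\|^2=|g|$. Let $U$ be the isometry induced by $(g,a)\mapsto(\phi(g),a)$. Then $b_k=U^{-k}\circ b\circ\phi^k$ is also a cocycle.

Let $\mathcal H=\ell^2(F\times\B\times\Z/2\sigma)$, with $F$ acting by left translation $\varpi$. Let $j_k$ be the inclusion of the summand indexed by $k$ modulo $2\sigma$, and define an isometry $S$ by $Sj_k=j_{k-1}U$. The cocycles $B_h=\sum_k\sqrt{w(h-k)}\,j_kb_k$ have finitely supported values, and
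\begin{equation}\label{Cocycle}
\|B_h(g)\|^2=D_h(g),\quad B_h\circ\phi=SB_{h+1},\quad \varpi(\phi(g))=S\varpi(g)S^{-1}.
\end{equation}

\subsection{Exponentiating}

We use the hyperboloid model in $\R\oplus\mathcal H$, with base point $o=(1,0)$. For $v\in\mathcal H$, let $E(v)$ be the exponential of the map $(u,\xi)\mapsto(\langle v,\xi\rangle,uv)$. Let $\lambda>0$ be small. In this subsection implied constants are independent of $\lambda$.

Define a representation by $\rho_0(a)=E(\lambda B_0(a))\varpi(a)$ for $a\in\B$. For each fixed $g$, we have $\rho_0(g)\varpi(g)^{-1}=E(\lambda B_0(g))+O(\lambda^2)$, and this map involves only a fixed finite set of coordinates. So by \eqref{Cocycle},
\[S^{-1}\rho_0(\phi(a))S=E(\lambda B_1(a))\exp(Z_a)\varpi(a),\]
where $Z_a=O(\lambda^2)$ is an infinitesimal isometry involving a fixed finite set of coordinates. For $h\in[0,1]$, put
\[\rho_h(a)=E(\lambda B_h(a))\exp(hZ_a)\varpi(a).\]
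This is a continuous path of representations with $\rho_1=S^{-1}(\rho_0\circ\phi)S$.

\begin{lemma}\label{Cosh}
Uniformly in $h\in[0,1]$ and $g\in F$,
\[\log\cosh\dist(o,\rho_h(g)o)=\tfrac12\lambda^2D_h(g)+O(\lambda^3|g|).\]
\end{lemma}

\begin{proof}
Let $1=g_0,\dots,g_n=g$ be the prefixes of the reduced word $g$, and put $v_i=B_h(g_i)-B_h(g_{i-1})$. Then $\rho_h(g)=R_1\cdots R_n\varpi(g)$, where $R_i=E(\lambda v_i)+O(\lambda^2)$. There is a fixed finite-dimensional coordinate subspace $\E$ such that $v_i$ lies in $\E_i=\varpi(g_{i-1})\E$ and $R_i$ is the identity on the orthogonal complement of $\R\oplus\E_i$. The spaces $\E_i$ and $\E_j$ are orthogonal unless $|i-j|$ is bounded. Let $\Pi_i$ be the projection to $\E_i$.

Put $(u_i,\xi_i)=R_i^{-1}\cdots R_1^{-1}o$, so that $u_n=\cosh\dist(o,\rho_h(g)o)$. Since $R_i^{-1}o$ lies on the hyperboloid, its first coordinate is $1+\frac12\lambda^2\|v_i\|^2+O(\lambda^3)$. Hence $\xi_i-\xi_{i-1}\in\E_i$, and
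\begin{align*}
u_i&=\big(1+\tfrac12\lambda^2\|v_i\|^2\big)u_{i-1}-\lambda\langle v_i,\xi_{i-1}\rangle+O\big(\lambda^3u_{i-1}+\lambda^2\|\Pi_i\xi_{i-1}\|\big),\\
\xi_i&=\xi_{i-1}-\lambda u_{i-1}v_i+O\big(\lambda^2u_{i-1}+\lambda^2\|\Pi_i\xi_{i-1}\|\big).
\end{align*}
Suppose inductively that $\|\Pi_j\xi_{j-1}\|\le u_{j-1}$ for $j<i$. For these $j$ we get $u_j=(1+O(\lambda))u_{j-1}$ and $\xi_j-\xi_{j-1}=-\lambda u_{j-1}v_j+O(\lambda^2u_{j-1})$. As $\Pi_i$ annihilates all but the last few of these differences,
\[\Pi_i\xi_{i-1}=-\lambda u_{i-1}\Pi_i\Big(\sum_{j<i}v_j\Big)+O(\lambda^2u_{i-1}).\]
This is $O(\lambda u_{i-1})$, which completes the induction when $\lambda$ is small. Substituting, we obtain
\[\log\frac{u_i}{u_{i-1}}=\lambda^2\Big(\tfrac12\|v_i\|^2+\sum_{j<i}\langle v_i,v_j\rangle\Big)+O(\lambda^3).\]
The main terms sum to $\frac12\lambda^2\|B_h(g)\|^2$.
\end{proof}

\subsection{Passing to finite dimensions}

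Let $\e_1>0$ be small in terms of $\e$ and $\sigma$. Put $\kappa=\lambda^2/2$. By Lemma \ref{Cosh}, we can fix $\lambda$ so that
\begin{equation}\label{Approx}
\big|\dist(o,\rho_h(g)o)-\kappa D_h(g)\big|<\e_1\kappa D_h(g)+1.
\end{equation}
Let $n_1$ be large. The inequalities \eqref{Approx} for $|g|\le4n_1$, and the identity $\rho_1=S^{-1}(\rho_0\circ\phi)S$ on generators, involve only finitely many coordinates. Choose a characteristic subgroup $F'$ of finite index in $F$ such that these coordinates remain distinct modulo $F'$. Replacing $F$ by $F/F'$ in the definition of $\mathcal H$, we obtain representations on a finite-dimensional hyperbolic space $\mathbb H$ that satisfy the same identity and the same finite set of strict inequalities. We keep the notation $\rho_h$. After a small perturbation fixing its ends, the path $h\mapsto\rho_h$ is smooth and is constant near $0$ and $1$.

Cut a long reduced word $g$ into blocks of between $n_1$ and $2n_1$ letters, and consider the corresponding chain of orbit points. By \eqref{Approx}, consecutive points are at least $\kappa n_1/C-1$ apart, and the Gromov product at each joint is at most $C\e_1\kappa n_1+C$. Here $C$ is independent of $\e_1$, $\lambda$ and $n_1$. In a hyperbolic space, a chain whose links are much longer than these Gromov products loses at each joint at most twice the bound on the product, plus a universal constant. Since $D_h$ is additive over the blocks up to a bounded error per joint, suitable $\e_1$ and $n_1$ give
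\begin{equation}\label{Global}
\big|\kappa^{-1}\dist(o,\rho_h(g)o)-D_h(g)\big|\le\e D_h(g)+C\qquad(g\in F).
\end{equation}
Extend the path to $\R$ by $\rho_{h+1}=S^{-1}(\rho_h\circ\phi)S$. Then \eqref{Global} holds for all $h$, and
\[g(y,h)=(\rho_h(g)y,h),\qquad t(y,h)=(S^{-1}y,h+1)\]
defines a proper action of $\G$ on $\mathbb H\times\R$. It is free because $\G$ is torsion-free.

\subsection{Cutting off the ends}

By \eqref{Global} and periodicity, the orbits $\rho_h(F)o$ are uniformly quasiconvex. The function $\zeta(y,h)=\dist(y,\rho_h(F)o)$ is continuous and $\G$-invariant, and its sublevel sets are cocompact. Fix a large number $r$, and let $Z=\{\zeta=r+1\}$.

Let $(y_0,h_0)\in Z$, translated so that $o$ is a nearest orbit point. Let $z\in[o,y_0]$ be at distance $r$ from $o$. Let $W$ be the closed half-space containing $y_0$ whose boundary meets $[o,y_0]$ orthogonally at $z$. Choose a compact interval $I$ about $h_0$ on which $\zeta(z,h)>r-1$. If $y\in W$, $h\in I$ and $o'\in\rho_h(F)o$, then $z$ is uniformly close to $[o,y]$ and far from $[o,o']$. It is therefore uniformly close to $[y,o']$, and
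\[\dist(z,o')\le\dist(y,o')+C,\]
with $C$ universal. It follows that $W\times I$ misses the orbits, and that its $\G$-translates form a locally finite family.

There is a smooth convex function on $\mathbb H$ that is positive on the interior of $W$ and zero elsewhere: compose the hyperbolic sine of the signed distance to $\partial W$ with a smooth convex function vanishing exactly on $(-\infty,0]$. Multiply it by a bump function of $h$ supported in $I$, and sum over $\G$. As $Z/\G$ is compact, some finite positive combination $\psi$ of such sums exceeds $1$ on $Z$.

The function $\psi$ is smooth, $\G$-invariant, convex on each slice $\mathbb H\times\{h\}$, and zero on the orbits. So each slice of $X=\{\psi\le1\}$ is convex, contains the orbit, and misses $Z$. Hence $X/\G$ is compact. By convexity, $1$ is a regular value of $\psi$ on each slice, so $h$ is a submersion on both $X$ and $\partial X$. Choose a $\G$-invariant vector field on $X$ that lifts $\partial/\partial h$, is tangent to $\partial X$, and is tangent to $\{o\}\times\R$. Its flow identifies $X$ with $Y\times\R$. Let $g_h$ be the hyperbolic metric of the slice, with distances multiplied by $\kappa^{-1}$. This proves Proposition \ref{Fibres}. \qed

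\section{Filling Loops}\label{s:Filling}

For $h\in\R$, let $T_h$ be the Cayley tree of $F$ in which the distance between $x$ and $y$ is $|\phi^{\lfloor h\rfloor}(x^{-1}y)|$. By the stability of quasigeodesics, there is $K=K(\phi)$ with the following property. For all $x,y\in F$ and $k\in\Z$, there is an orientation-preserving homeomorphism between the geodesics $[x,y]$ in $T_k$ and in $T_{k+1}$ such that the vertices nearest to corresponding points are at most $K$ apart in $T_k$. We use this $K$ in the definition of stacks.

Given a small $\e$, choose $\sigma$ as in Lemma \ref{Slow} and Proposition \ref{StackArea}, and then $Y$ as in Proposition \ref{Fibres}. By cocompactness there is $\delta\in(0,1)$ such that $g_h$ and $g_{h'}$ are $(1+\e)$-bi-Lipschitz when $|h-h'|\le\delta$. Let $\eta\le\e^2\delta$ be the reciprocal of an integer. Our space is
\[X_M=(Y\times\R,\ g_h+M^2dh^2).\]
It is contractible, and $\G$ acts freely, properly and cocompactly by isometries. We call $h$ the height. We shall prove that for large $M$, every loop $\gamma$ of length $L$ satisfies
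\begin{equation}\label{Goal}
\Fill(\gamma)\le(1+O(\e))\frac{L^2}{4\pi}.
\end{equation}
Theorem \ref{Main} follows, since the implied constant is absolute. {\em From now on $C$ may depend on all the choices made so far, but not on $M$.}

\subsection{Short loops}\label{ss:Short}

If $L\le\delta M$, then $\gamma$ lies in a slab $Y\times I$ that is $(1+\e)$-bi-Lipschitz to the product of $(Y,g_h)$ with an interval. This product is CAT(0), so it satisfies the Euclidean isoperimetric inequality \cite{Re}. This gives \eqref{Goal}. Henceforth $L>\delta M$.

\subsection{Staircases}

A {\em staircase} is a loop made up of vertical steps $\{xo\}\times[h,h+\eta]$ and of $g_h$-geodesics in $Y\times\{h\}$ between points of $Fo$, where $h\in\eta\Z$. Bracketings of the steps are defined as in Section \ref{s:Circuits}. A bracket joining the steps over $xo$ and $yo$ has weight $\int_h^{h+\eta}D_u(x^{-1}y)\,du$.

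\begin{lemma}\label{Stair}
Suppose that $M$ is large. If a staircase $c$ of length $L'$ has a bracketing of total weight $\A$, then $\Fill(c)\le(1+O(\e))M\A+CL'$.
\end{lemma}

\begin{proof}
There are at most $CL'/M$ brackets. Span each by the product of the $g_h$-geodesic $[xo,yo]$ with $[h,h+\eta]$. By Proposition \ref{Fibres}(3), these rectangles have total area at most $(1+O(\e))M\A+CL'$. What remains is a family of horizontal loops of total length at most $C(\A+L')$. The slices satisfy a uniform linear isoperimetric inequality, so these loops can be filled with area $C(\A+L')\le\e M\A+CL'$.
\end{proof}

Divide $\gamma$ into $n=\lceil L/\e\delta M\rceil$ arcs of equal length. Then $n\ge1/\e$ and $\e\delta M/2\le L/n\le\e\delta M$. Choose $h_i\in\eta\Z$ within $\eta$ of the height of the $i$-th division point, and $x_i\in F$ such that $(x_io,h_i)$ is within $\eta M+C$ of that point. Let $c$ be the staircase that runs horizontally from $(x_io,h_i)$ to $(x_{i+1}o,h_i)$, and then vertically to height $h_{i+1}$. We call these $n$ horizontal segments its stations, and put $m_i=D_{h_i}(x_i^{-1}x_{i+1})$.

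Comparing each arc with a product metric, and using Proposition \ref{Fibres}(3), we get
\[m_i^2+M^2(h_{i+1}-h_i)^2\le\ell^2,\qquad\text{where }\ell=(1+O(\e))L/n.\]
In particular $c$ has length at most $2L$. The Sector Lemma now shows that
\begin{equation}\label{UseSector}
\frac M2\sum_im_i\,d(z_i,z_{q(i)})\le(1+O(\e))\frac{L^2}{4\pi}
\end{equation}
whenever $q$ is planar and the $z_i$ are points of a metric space with $d(z_i,z_{i+1})\le|h_i-h_{i+1}|$.

The annulus between $\gamma$ and $c$ consists of $n$ loops of length at most $5L/n$. By Subsection \ref{ss:Short}, they can be filled with total area $O(\e)L^2$. So it suffices to prove \eqref{Goal} with $\Fill(c)$ in place of $\Fill(\gamma)$.

\subsection{Loops of moderate length}

Suppose that $L\le M(\log M)^2$. Then $n\le C(\log M)^2$, and $c$ has at most $Cn$ steps. We write $\mathrm{poly}(n)$ for any quantity bounded by a fixed polynomial in $n$, and note that $M\,\mathrm{poly}(n)\le\e L^2$ for large $M$. By Lemma \ref{Stair} and \eqref{UseSector}, it suffices to find a bracketing, points $z_i$ and a planar $q$ with
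\begin{equation}\label{Moderate}
\A\le(\tfrac12+\e)\sum_im_i\,d(z_i,z_{q(i)})+\mathrm{poly}(n).
\end{equation}

A bracket between heights $h$ and $h+\eta$, with steps over $xo$ and $yo$, has a lower side $[x,y]\subset T_h$ and an upper side $[x,y]\subset T_{h+\eta}$. We identify these by the identity if $T_h=T_{h+\eta}$, and otherwise by the homeomorphism chosen above. Take a bracketing that minimises the total length of the lower sides.

Draw the brackets as disjoint strips across a disc. The complementary regions are the vertices of a tree $\mathcal T$, whose edges we give length $\eta$. Let $z_i$ be the region containing the $i$-th station; then $d(z_i,z_{i+1})\le|h_i-h_{i+1}|$. Each region has a height $h$. The sides of its brackets, together with the geodesics $[x_i,x_{i+1}]$ of its stations, form a closed path in $T_h$. Match the edges of this path in opposite pairs, without crossings. No side is matched with itself.

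Two brackets that both lie above a region, or both below it, share a bounded number of matched edges. (This is the bounded singularities argument of \cite{BG2}.) For otherwise their lower sides $[x,y]$ and $[x',y']$ would overlap with opposite orientations. Bracketing $y$ with $x'$ and $y'$ with $x$ would then create no crossing and would reduce the total length.

The matchings and identifications organise the points of all the sides into disjoint {\em leaves}. We ignore the finitely many leaves that meet a vertex. A leaf never backtracks in $\mathcal T$, so it joins two distinct stations $i,j$ and follows the geodesic $[z_i,z_j]$. The leaves joining $i$ to $j$ form a {\em band}. A leaf trapped between two leaves of a band belongs to that band, so a band meets each side on its route in an interval. There are at most $n^2$ bands.

Cut a band at the regions where its height changes direction. This divides it into at most $Cn$ monotone parts. In each part, the vertices nearest to the ends of the intervals define a stack, which we extend by constant sequences. At a change of direction the averaged width of this stack is bounded, by the preceding observation and \eqref{AvWidth}. Let $m_{ij}$ be the $D_{h_i}$-distance between the vertices nearest to the ends of the band's interval in station $i$. By Proposition \ref{StackArea}, the integrals of the averaged widths along the band have sum at most
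\[(\tfrac12+\e)\,d(z_i,z_j)(m_{ij}+m_{ji})+\mathrm{poly}(n).\]
The intervals of the bands cover the lower side of each bracket. So by \eqref{AvWidth} and the triangle inequality, $\A$ is at most the sum of these quantities over all bands, plus $\mathrm{poly}(n)$. Since $D_h$ is additive along geodesics of $T_h$ up to a uniform error, $\sum_jm_{ij}\le m_i+Cn$.

Let $q(i)$ be a station joined to $i$ by a band with $d(z_i,z_{q(i)})$ maximal, and put $q(i)=i$ if there is no such band. Bands are disjoint, so $q$ is planar, and \eqref{Moderate} follows.

\subsection{Long loops}

For $L>M(\log M)^2$ we prove \eqref{Goal} by induction on $\lceil L\rceil$. Put $R=M\log L$. In this range $R/L\to0$ uniformly as $M\to\infty$.

Suppose that two points divide $\gamma$ into arcs of lengths $M\le L_1\le L_2$ and are at distance at most $L_1/4$. A geodesic between them divides $\gamma$ into two loops, each of length at most $L-3M/4$. As
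\[(L_1+L_1/4)^2+(L_2+L_1/4)^2\le L^2,\]
the inductive hypothesis gives \eqref{Goal} with the same constant. So we may assume that the distance $d_\gamma$ along $\gamma$ satisfies
\begin{equation}\label{ChordArc}
d_\gamma(x,y)\le4\dist(x,y)+M.
\end{equation}
We identify $xt^k\in\G$ with $(xo,k)\in X_M$.

\begin{lemma}
The loop $\gamma$ lies within $CR$ of a peripheral coset.
\end{lemma}

\begin{proof}
Distances in $X_M$ lie between those in $X_1$ and $M$ times them. So a path of length at most $2L$ between elements of $\G_p$ is at Hausdorff distance at most $CM$ from an edge-path of length at most $CL$. By Theorem \ref{Osin}(1), the vertices of a relative geodesic with the same ends lie within $CR$ of the path.

Let $x,y$ be antipodal on $\gamma$, and join elements of $\G_p$ within $CM$ of them by a relative geodesic. Each of its vertices is within $CR$ of both halves of $\gamma$. By \eqref{ChordArc}, it is therefore within $CR$ of $x$ or of $y$. Since $\dist(x,y)\ge L/10$, some edge joins a vertex near $x$ to a vertex near $y$, and this edge lies in a peripheral coset $Q$.

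Moving $x$ and $y$ a distance at most $M$ round $\gamma$ gives a coset $Q'$ that is also within $CR$ of both. Join $Q$ to $Q'$ by one relative geodesic with its ends within $CR$ of $x$, and by another with its ends within $CR$ of $y$. All their vertices are within $CR$ of $x$ and $y$ respectively. So $Q=Q'$, by Theorem \ref{Osin}(2). Now move $x$ all the way round $\gamma$.
\end{proof}

Call this coset $Q$. It is a translate of a triangular group $P\rtimes\langle\tau\rangle$, and we give $P$ the length $D_0$. Put $k_i=\lfloor h_i/p\rfloor$, so that $|k_i-k_{i+1}|\le1$. By Lemma \ref{Proj}(1), the pairs
\[\big(\pi(x_it^{pk_i}),\ \pi(x_{i+1}t^{pk_i})\big)\]
are the stations of a circuit $c'$ of size $n$ in $Q$, for a fixed set $\Theta$. By Lemma \ref{Slow}, and Lemma \ref{Proj}(2) for the length $D_{h_i-pk_i}$, their masses are at most $(1+\e)m_i+C$. Hence $m(c')\le2L$, and for some planar $q$,
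\[pN(c')\le\frac{1+\e}2\sum_im_i|h_i-h_{q(i)}|+C(L+n^2).\]
Apply Proposition \ref{CircuitProp} with $\e^2\delta/p$ in place of $\e$. Using \eqref{UseSector} with $z_i=h_i$, and the bound $n\le2L/\e\delta M$, we obtain
\begin{align*}
MpA(c')&\le(1+O(\e))\frac{L^2}{4\pi}+4\e L^2+C\Big(ML+\frac{L^2}M\Big)\\
&\le(1+O(\e))\frac{L^2}{4\pi}.
\end{align*}

We realise $c'$ as a staircase of length at most $CL$. Each step of $c'$ becomes a vertical segment of height $p$ rising from its lower end, followed by a bounded horizontal segment. By Lemma \ref{Slow}, an optimal bracketing of the circuit gives a bracketing of the staircase of weight at most $(1+\e)pA(c')+Cn$. So Lemma \ref{Stair} gives
\[\Fill(c')\le(1+O(\e))\frac{L^2}{4\pi}.\]

It remains to fill the annulus between $c$ and $c'$. If two elements of $\G_p$ are at most $CM$ apart in $X_M$, they differ by a bounded power of $t^p$ and an element of $F$ of length at most $CM$. By Lemma \ref{Proj}, their projections to $Q$ are then at most $CM$ apart. Subdividing a geodesic, we deduce that
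\[\dist(x,\pi(x))\le C(\dist(x,Q)+M)\qquad(x\in\G_p).\]
Thus corresponding stations of $c$ and $c'$ are at most $CR$ apart. In both staircases, the path from the start of one station to the start of the next has length at most $CM$. Joining every $\lceil\log L\rceil$-th pair of corresponding stations therefore divides the annulus into at most $CL/R$ loops, each of length at most $CR<L/2$. By induction, each has filling area at most the square of its length. Their total area is at most $CRL\le\e L^2$ for large $M$, whatever the absolute constant in \eqref{Goal} may be, provided $\e$ is small. This closes the induction and completes the proof of Theorem \ref{Main}. \qed

\section{Optimality and Comparison Triangles}

\begin{proof}[Proof of Corollary \ref{Iota}]
Theorem \ref{Main} gives $\iota(\G)\le1/4\pi$. If $\G$ is hyperbolic, the space in that theorem satisfies a linear isoperimetric inequality, so $\iota(\G)=0$. Conversely, a complete geodesic space with $\limsup\delta_X(L)/L^2<1/4\pi$ is Gromov hyperbolic \cite{W1}.

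Suppose that Gersten's group acts geometrically on a proper geodesic space $X$ with $\limsup\delta_X(L)/L^2\le1/4\pi$. By \cite[Theorem 1.1]{W2}, the asymptotic cones of $X$ are CAT(0). The subgroup $\langle a,t\rangle\cong\Z^2$ is undistorted, by Lemma \ref{Proj}(1) with $p=1$. So stable translation length extends to a norm on $\R^2$, and this normed plane embeds isometrically in an asymptotic cone. The norm is therefore Euclidean. But $t$, $ta^{-1}=b^{-1}tb$ and $ta^{-2}=c^{-1}tc$ are three distinct collinear points of equal norm, which is impossible.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Triangles}]
By \cite[Theorem 1.3]{W2}, for each $\nu\in(0,1)$ there is $C_\nu>1/4\pi$ such that the required comparison holds in every proper geodesic space with $\delta_X(L)\le C_\nu L^2$ for all $L$. Theorem \ref{Main} provides such a space.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BFH} M. Bestvina, M. Feighn and M. Handel, The Tits alternative for ${\rm Out}(F_n)$ I: Dynamics of exponentially-growing automorphisms, \textit{Ann. of Math. (2)}, {\bf 151} (2000), 517--623.

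\bibitem{BFH2} M. Bestvina, M. Feighn and M. Handel, The Tits alternative for ${\rm Out}(F_n)$ II: A Kolchin type theorem, \textit{Ann. of Math. (2)}, {\bf 161} (2005), 1--59.

\bibitem{BG2} M.R. Bridson and D. Groves, The quadratic isoperimetric inequality for mapping tori of free group automorphisms II: The general case, arXiv:math/0610332.

\bibitem{BG} M.R. Bridson and D. Groves, The quadratic isoperimetric inequality for mapping tori of free group automorphisms, \textit{Mem. Amer. Math. Soc.}, {\bf 203} (2010), no. 955.

\bibitem{Br} P. Brinkmann, Dynamics of free group automorphisms, arXiv:math/0308199.

\bibitem{BIM} M. Burger, A. Iozzi and N. Monod, Equivariant embeddings of trees into hyperbolic spaces, \textit{Int. Math. Res. Not.} (2005), no. 22, 1331--1369.

\bibitem{DL} F. Dahmani and R. Li, Relative hyperbolicity for automorphisms of free products and free groups, \textit{J. Topol. Anal.}, {\bf 14} (2022), 55--92; arXiv:1901.06760.

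\bibitem{De} L. Delage, Which $F_3$-by-$\Z$s are CAT(0)?, arXiv:2602.08759.

\bibitem{GL} F. Gautero and M. Lustig, The mapping-torus of a free group automorphism is hyperbolic relative to the canonical subgroups of polynomial growth, arXiv:0707.0822.

\bibitem{Ge} S.M. Gersten, The automorphism group of a free group is not a CAT(0) group, \textit{Proc. Amer. Math. Soc.}, {\bf 121} (1994), 999--1002.

\bibitem{Gh} P. Ghosh, Relative hyperbolicity of free-by-cyclic extensions, \textit{Compos. Math.}, {\bf 159} (2023), 153--183.

\bibitem{Ha} U. Haagerup, An example of a non nuclear $C^*$-algebra, which has the metric approximation property, \textit{Invent. Math.}, {\bf 50} (1979), 279--293.

\bibitem{HW} M.F. Hagen and D.T. Wise, Cubulating hyperbolic free-by-cyclic groups: the general case, \textit{Geom. Funct. Anal.}, {\bf 25} (2015), 134--179.

\bibitem{Li} M. Linton, The geometry of subgroups of mapping tori of free groups, arXiv:2510.03145.

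\bibitem{LW} A. Lytchak and S. Wenger, Isoperimetric characterization of upper curvature bounds, \textit{Acta Math.}, {\bf 221} (2018), 159--202.

\bibitem{Ma} N. Macura, Quadratic isoperimetric inequality for mapping tori of polynomially growing automorphisms of free groups, \textit{Geom. Funct. Anal.}, {\bf 10} (2000), 874--901.

\bibitem{O1} D.V. Osin, Relatively hyperbolic groups: intrinsic geometry, algebraic properties, and algorithmic problems, \textit{Mem. Amer. Math. Soc.}, {\bf 179} (2006), no. 843.

\bibitem{O2} D.V. Osin, Peripheral fillings of relatively hyperbolic groups, \textit{Invent. Math.}, {\bf 167} (2007), 295--326.

\bibitem{Re} Yu.G. Reshetnyak, Non-expansive maps in a space of curvature no greater than $K$, \textit{Sibirsk. Mat. Zh.}, {\bf 9} (1968), 918--927.

\bibitem{Su} Q. Sun, Quadratic isoperimetric inequality for mapping tori of hyperbolic groups, arXiv:2312.08954.

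\bibitem{W1} S. Wenger, Gromov hyperbolic spaces and the sharp isoperimetric constant, \textit{Invent. Math.}, {\bf 171} (2008), 227--255.

\bibitem{W2} S. Wenger, Spaces with almost Euclidean Dehn function, \textit{Math. Ann.}, {\bf 373} (2019), 1177--1210; arXiv:1707.01398.

\end{thebibliography}
\end{document}
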